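\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mJ}{\mathcal{J}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\bp}{\bar\partial}
\newcommand{\ind}[1]{\mathbf{1}_{#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Norms of the powers of the Beurling--Ahlfors transform]{The exact $L^p$ norms of all powers of the Beurling--Ahlfors transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the $L^p(\CC)$ norm, $1<p<\infty$, of every power $S^k$ of the Beurling--Ahlfors transform, and so prove a conjecture of Dragi\v{c}evi\'c. The same number is the optimal constant for the whole class of planar Riesz transforms of order $2k$ with operator coefficients. The complex method of rotations then gives explicit dimension-free bounds for Riesz transforms of even order on $\R^d$.
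\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a positive integer and let $P$ be a homogeneous polynomial of degree $2k$ on $\R^d$. Define $T_P$ by
\[
\widehat{T_Pf}(\xi)=\frac{P(\xi)}{|\xi|^{2k}}\,\widehat f(\xi).
\]
When $P$ is harmonic, $(-1)^kT_P$ is the Riesz transform of order $2k$, whose kernel is a multiple of $P(x)|x|^{-d-2k}$, see \cite[p.~73]{St}. On $\R^2=\CC$ the harmonic polynomials of degree $2k$ are spanned by $\xi^{2k}$ and $\bar\xi^{2k}$. The planar Riesz transforms of order $2k$ are therefore the linear combinations of $S^k$ and $S^{-k}$, where $S$ is the Beurling--Ahlfors transform, with symbol $\bar\xi/\xi$.

These planar operators also control the theory in higher dimensions. The complex method of rotations of Iwaniec and Martin \cite{IM} writes every Riesz transform of even order as an average of copies of $S^k$. Kucharski, Wr\'obel and Zienkiewicz \cite{KWZ} used this method to bound maximal Riesz transforms by Riesz transforms uniformly in the dimension; see \cite{KK} for a later proof. Estimates obtained by rotations inherit their constants from the plane, and the problem of finding the planar constants goes back to \cite{IM}.

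Write $p^*=\max(p,\frac p{p-1})$. For the first power, Iwaniec \cite{Iw} conjectured in 1982 that $\|S\|_{p\to p}=p^*-1$. After a long series of partial results, see for instance \cite{BJ}, this was recently proved by Agazzi, Astala, Ba\~nuelos et al.\ \cite{A}. Iteration gives $\|S^k\|_{p\to p}\le(p^*-1)^k$, which is far from the truth. Dragi\v{c}evi\'c, Petermichl and Volberg \cite{DPV} found that the growth in $k$ is $k^{1-2/p^*}$. Carbonaro, Dragi\v{c}evi\'c and Kova\v{c} \cite{CDK} determined the joint dependence on $k$ and $p$ up to absolute constants. Testing on power functions gives the lower bound
\[
N_k(p):=\prod_{j=0}^{k-1}\frac{j+1-1/p^*}{j+1/p^*}
=\frac{\Gamma(1/p^*)\,\Gamma(k+1-1/p^*)}{\Gamma(1-1/p^*)\,\Gamma(k+1/p^*)},
\]
and Dragi\v{c}evi\'c \cite{Dr} conjectured that this is the norm. Our main result proves the conjecture for all $k$ and all $p$.

\begin{theorem}\label{thm1}
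For every positive integer $k$ and every $p\in(1,\infty)$,
\[
\|S^k\|_{L^p(\CC)\to L^p(\CC)}=N_k(p).
\]
\end{theorem}

For example, $\|S^2\|_{p\to p}=(p-1)(2p-1)/(p+1)$ when $p\ge2$. The upper bound holds in a more general form, which is a sharp inequality of Bernstein type for homogeneous multipliers.

\begin{theorem}\label{thm2}
Let $H_1,H_2$ be Hilbert spaces. Let $P$ be a homogeneous polynomial of degree $2k$ on $\R^2$ whose coefficients are bounded operators from $H_1$ to $H_2$. Then for $p\in(1,\infty)$,
\[
\|T_Pf\|_{L^p(\R^2;H_2)}\le N_k(p)\,\max_{|\xi|=1}\|P(\xi)\|\;\|f\|_{L^p(\R^2;H_1)}.
\]
\end{theorem}

We record two consequences. The first identifies, for $d=2$, even order and $p\le2$, the best constant in the inequality of Duoandikoetxea and Rubio de Francia \cite{DR}. The second holds in every dimension, and we do not claim that it is sharp.

\begin{cor}\label{cor}
\textup{(a)} Let $Y_1,Y_2$ be the real and imaginary parts of $\xi^{2k}$ and let $1<p\le2$. The norm of $f\mapsto(T_{Y_1}f,T_{Y_2}f)$ from $L^p(\R^2)$ to $L^p(\R^2;\CC^2)$ is $N_k(p)$.

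\textup{(b)} Let $d\ge2$, $1<p<\infty$ and $P(\xi)=\sum_{|\gamma|=2k}c_\gamma\xi^\gamma$ on $\R^d$. Then
\[
\|T_P\|_{L^p(\R^d)\to L^p(\R^d)}\le\frac{N_k(p)}{k!}\Big(\sum_\gamma\gamma!\,|c_\gamma|^2\Big)^{1/2}.
\]
\end{cor}

The exact norms for odd orders, and for orders $2k\ge4$ in dimensions $d\ge3$, are not determined here.

\subsection{Structure of the paper and our methods}
The proof of Theorem \ref{thm2} has four ingredients. It does not use the result of \cite{A}.

The first is a localization. Since $T_P\Delta^k$ is a differential operator, the $L^2$ norm of $T_Pf$ outside an open set $\Omega$ is controlled by the distance from $f$ to $\Delta^kC_c^\infty(\Omega)$. The idea of subtracting a term on which the Riesz transform acts locally, and treating the rest in $L^2$, comes from the weak type estimate of Ouyang, Spector and Stockdale \cite{OSS}. In Section \ref{sec:loc} we reduce the problem to a non-homogeneous inequality for these distances. We then integrate over the multiples of $f$, as is done for Burkholder's function in \cite{BMS}.

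The second ingredient compares the distances of orders $j$ and $j+1$. In Section \ref{sec:bd} we bound their difference by a boundary integral, with the constant $2j+1$ that occurs for a disc. The tool is a quadratic expression in a polyharmonic function which is subharmonic. For biharmonic functions it is the expression used by Miranda \cite{Mi}. This is the step that is specific to the plane.

The third ingredient is the choice of $\Omega$. We minimize a weighted sum of all the distances plus a cost for the area. Enlarging an almost minimal set by a Hele-Shaw flow cannot gain much, and this bounds the boundary integrals. We need no regularity of minimizers, because the flow is smooth at almost every time \cite{Mo,FRS}. This is done in Section \ref{sec:gr}.

The last ingredient is a one-parameter family of weights that carries mass from order $0$ to order $k$. It is described in Section \ref{sec:we}, where the proof is completed. The weights are admissible because of a discrete inequality of Hardy type, proved in Section \ref{sec:ha}. That section is elementary and can be skipped at first.

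\subsection{Notation}
\begin{enumerate}
\item We write $\partial,\bp$ for the Wirtinger derivatives, $B(z,r)$ for an open disc, and $|E|$ for the area of $E$. Also $(a)_j=a(a+1)\cdots(a+j-1)$.

\item Unless stated otherwise $1<p<2$, and
\[
s=1/p,\qquad\beta=1-s,\qquad\alpha=s-\beta,\qquad G_j=(s)_j/(\beta)_j.
\]
Thus $0<\beta<\frac12<s$, $N_k(p)=G_k$, and $(j+\beta)G_{j+1}=(j+s)G_j$.

\item A \emph{smooth domain} is a nonempty bounded open set with $C^\infty$ boundary, not necessarily connected. For such $\Omega$, $\mH_\Omega[b]$ is the harmonic extension of $b\in C(\partial\Omega)$. The function $v_\Omega$ solves $-\Delta v_\Omega=1$ in $\Omega$ and vanishes on $\partial\Omega$.

\item For functions of $t>0$ we put $D=t\frac{d}{dt}$.

\item We let $\psi_0(t)=e^{-t}$ and, for $j\ge0$,
\[
\varphi_j(t)=\frac{t^j}{j!}\int_0^1y^j(1-y)^je^{-ty}\,dy,\qquad
\psi_{j+1}(t)=\frac{t^{j+1}}{j!}\int_0^1y^{j+1}(1-y)^je^{-ty}\,dy.
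\]
These positive functions satisfy
\begin{equation}\label{eq:phi}
D\varphi_j=j\varphi_j-\psi_{j+1}=\psi_j-(j+1)\varphi_j,\qquad
\psi_{j+1}=\tfrac t2(\varphi_j-\varphi_{j+1}).
\end{equation}
The first equality follows by differentiation. The second follows by differentiation after the substitution $y\to y/t$, and the third by integrating by parts in $\varphi_{j+1}$. Fubini's theorem gives
\begin{equation}\label{eq:mellin}
G_j\int_0^\infty t^\beta\psi_j(t)\,\frac{dt}t=\Gamma(\beta),\qquad j\ge0.
\end{equation}
\end{enumerate}

\section{Localization}\label{sec:loc}

Let $f\in C_c^\infty(\CC;\CC^N)$. For a bounded open set $\Omega$, possibly empty, let $\mN_j(\Omega)$ be the closure of $\Delta^jC_c^\infty(\Omega;\CC^N)$ in $L^2(\CC;\CC^N)$. Put
\[
\mE_j(\Omega)=\operatorname{dist}_{L^2}(f,\mN_j(\Omega))^2.
\]
The spaces $\mN_j(\Omega)$ decrease with $j$ and increase with $\Omega$. We have $\mE_0(\Omega)=\int_{\Omega^c}|f|^2$, and each $\mE_j$ is continuous along increasing sequences of sets. For $\Theta>0$ define
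\[
E(\Theta)=\inf_\Omega\big(\mE_k(\Omega)+\Theta|\Omega|\big).
\]
All upper bounds in the paper follow from the next statement.

\begin{theorem}\label{thm3}
For $1<p<2$ and $f\in C_c^\infty(\CC;\CC^N)$,
\[
\int_0^\infty\frac{t^s\psi_k(t)}{G_k}\,E(G_k^2t^{-2s})\,\frac{dt}t
\le\int_\CC\int_0^\infty t^se^{-t}\min(|f(z)|^2,t^{-2s})\,\frac{dt}t\,dz.
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm2}]
The case $p=2$ is Plancherel's theorem. The adjoint of $T_P$ has the same form, so we may assume $p<2$. We may also assume that $\max_{|\xi|=1}\|P(\xi)\|=1$ and, by density, that $H_1=\CC^N$ and $f\in C_c^\infty$.

Since $T_P\Delta^ku=P(\nabla)u$, the function $T_Pg$ vanishes outside $\Omega$ for every $g\in\mN_k(\Omega)$. As $T_P$ is a contraction on $L^2$, we get $\int_{\Omega^c}|T_Pf|^2\le\mE_k(\Omega)$. Hence
\[
\int_\CC\min(|T_Pf|^2,\Theta)\le E(\Theta).
\]
Insert this in Theorem \ref{thm3}, replace $f$ by $f/y$, and integrate against $y^{p-1}dy$. We have
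\[
\int_0^\infty\min(x^2/y^2,t^{-2s})\,y^{p-1}dy=\Big(\frac1p+\frac1{2-p}\Big)x^pt^{1-2s},
\]
so the result is
\[
\|T_Pf/G_k\|_p^p\;G_k\int_0^\infty t^\beta\psi_k\,\frac{dt}t\le\|f\|_p^p\int_0^\infty t^\beta\psi_0\,\frac{dt}t.
\]
By \eqref{eq:mellin} this says that $\|T_Pf\|_p\le G_k\|f\|_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1} and Corollary \ref{cor}]
The upper bounds in Theorem \ref{thm1} and in part (a) are special cases of Theorem \ref{thm2}. The lower bound is known \cite{DPV,Dr}, and we recall the example. The operator $S^k$ is its own transpose, so it suffices to consider $p\le2$. Take a real $\chi\in C_c^\infty(\CC)$ equal to $1$ near the origin and let
\[
u(z)=|z|^{2k-2s}\big(\chi(\varepsilon z)-\chi(z/\varepsilon)\big),\qquad f=\partial^k\bp^ku.
\]
Then $S^kf=\partial^{2k}u$. Where the cutoff equals $1$ we have $|f|=(\beta)_k^2|z|^{-2/p}$ and $|S^kf|=(\beta)_k(s)_k|z|^{-2/p}$. The two transition annuli contribute $O(1)$ to the integrals of the $p$-th powers. Therefore $\|S^kf\|_p/\|f\|_p\to G_k$ as $\varepsilon\to0$. Since $f$ is real, $|S^kf|^2=|T_{Y_1}f|^2+|T_{Y_2}f|^2$, and (a) follows as well.

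For (b) we use the rotation formula of \cite{IM} in the form
\[
\frac{P(\xi)}{|\xi|^{2k}}=\frac{(d)_k}{k!}\int_{S^{2d-1}}P(\zeta)\Big(\frac{\xi\cdot\bar\zeta}{|\xi\cdot\bar\zeta|}\Big)^{2k}d\zeta,
\]
where $d\zeta$ is the uniform probability measure on the unit sphere of $\CC^d$. By unitary invariance it is enough to check it at $\xi=e_1$, where it reduces to $\int|\zeta_1|^{2k}d\zeta=k!/(d)_k$. For almost every $\zeta$ the last factor is, after a linear change of variables in $\R^d$, the symbol of $S^k$ acting in two of the variables. Its multiplier norm is therefore $N_k(p)$. Finally, $\int|P|^2d\zeta=\sum\gamma!|c_\gamma|^2/(d)_{2k}$ and $(d)_k^2\le(d)_{2k}$.
\end{proof}

From now on $k$, $p$ and $f$ are fixed as in Theorem \ref{thm3}.

\section{A boundary inequality}\label{sec:bd}

Let $\Omega$ be a smooth domain and let $g_j$ be the orthogonal projection of $f$ onto $\mN_j(\Omega)$. In $\Omega$ we have $g_0=f$ and $g_j=\Delta^ju_j$, where $u_j\in H_0^{2j}(\Omega)$ solves $\Delta^{2j}u_j=\Delta^jf$. By elliptic regularity $u_j$ and $g_j$ are smooth on $\overline\Omega$. Values on $\partial\Omega$ are always taken from inside.

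\begin{pro}\label{pro:bd}
For every smooth domain $\Omega$ and every $j\ge0$,
\[
(2j+1)\big(\mE_{j+1}(\Omega)-\mE_j(\Omega)\big)\le\int_\Omega\mH_\Omega\big[|g_j-g_{j+1}|^2\big].
\]
\end{pro}

\begin{proof}
Both sides are sums over the coordinates of $f$, so we may assume $N=1$. Put $m=2j$ and $w=u_j-\Delta u_{j+1}$. Then $w\in C^\infty(\overline\Omega)$, its derivatives of order less than $m$ vanish on $\partial\Omega$, and
\[
\Delta^{m+1}w=0,\qquad\Delta^jw=g_j-g_{j+1},\qquad\int_\Omega|\Delta^jw|^2=\mE_{j+1}(\Omega)-\mE_j(\Omega).
\]
Define
\[
Q=\sum_{a,b=0}^m(-1)^{a+b}\,\partial^a\bp^bw\cdot\partial^{m-a}\bp^{m-b}\bar w.
\]
Conjugation exchanges the terms $(a,b)$ and $(m-b,m-a)$, so $Q$ is real. Since $m$ is even, we have the telescoping identity
\[
\partial\sum_{a=0}^m(-1)^a\partial^aF\,\partial^{m-a}F'=F\,\partial^{m+1}F'+\partial^{m+1}F\,F',
\]
and the same holds for $\bp$. Applying both and using $\Delta^{m+1}w=0$ we obtain
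\[
\partial\bp Q=|\partial^{m+1}w|^2+|\bp^{m+1}w|^2\ge0.
\]
Thus $Q\le\mH_\Omega[Q]$.

On $\partial\Omega$ only the $m+1$ terms with $a+b=m$ survive. Such a term equals $|\partial^a\bp^bw|^2$. The $m$-th normal derivative is the only derivative of $w$ of order $m$ that can be nonzero on $\partial\Omega$, so this term equals $4^{-m}|\Delta^jw|^2$. Hence
\[
Q=(m+1)4^{-m}|g_j-g_{j+1}|^2\quad\text{on }\partial\Omega.
\]

To integrate a term of $Q$, move $|m-a-b|$ derivatives from the factor of higher order to the other one. There are no boundary terms, and the sign $(-1)^{a+b}$ cancels. What remains is $\int_\Omega|\partial^{a'}\bp^{b'}w|^2$ with $a'+b'=m$. By Plancherel's theorem, applied to $w$ extended by zero, this is $4^{-m}\int_\Omega|\Delta^jw|^2$. Therefore
\[
\int_\Omega Q=(m+1)^24^{-m}\big(\mE_{j+1}(\Omega)-\mE_j(\Omega)\big),
\]
and the proposition follows.
\end{proof}

\section{Growth of domains}\label{sec:gr}

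In this section we find sets for which the right-hand side in Proposition \ref{pro:bd} is controlled by the area. Fix nonnegative numbers $a_1,\dots,a_k$, $m_0,\dots,m_{k-1}$ and $\lambda$. Fix continuous functions $L\ge0$ and $\mu>0$ on $\CC$, each equal to a positive constant outside a compact set. Put
\[
\mJ(\Omega)=\sum_{j=1}^ka_j\mE_j(\Omega)+\int_\Omega L,\qquad h=\inf_\Omega\mJ(\Omega),\qquad Z=\{L=0\},
\]
where the infimum is over bounded open sets.

\begin{pro}\label{pro:gr}
Suppose that for all $z\notin Z$ and all $g_1,\dots,g_k\in\CC^N$ we have, with $g_0=f(z)$,
\begin{equation}\label{eq:hyp}
\sum_{j=1}^ka_j|g_j|^2-L(z)\ge\mu(z)\Big(\sum_{j=0}^{k-1}m_j|g_j-g_{j+1}|^2-\lambda\Big).
\end{equation}
Then there are smooth domains $\Omega^i\supset Z$ of uniformly bounded area such that, as $i\to\infty$, $\mJ(\Omega^i)\to h$ and
\[
\sum_{j=0}^{k-1}(2j+1)m_j\big(\mE_{j+1}(\Omega^i)-\mE_j(\Omega^i)\big)\le\lambda|\Omega^i|+o(1).
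\]
\end{pro}

We need two lemmas. The first collects known facts on the Hele-Shaw flow, and its proof is given in the Appendix.

\begin{lemma}\label{lem:hs}
Let $\Omega$ be a smooth domain and let $\zeta$ be a measure on $\partial\Omega$ with positive continuous density. There is an increasing family of bounded open sets $\Omega_\sigma$, $\sigma\ge0$, with $\Omega_0=\Omega$ and $|\Omega_\sigma\setminus\Omega|=\sigma\zeta(\partial\Omega)$, which has the following properties.
\begin{enumerate}
\item For $\sigma>0$ we have $\overline\Omega\subset\Omega_\sigma=\bigcup_{\sigma'<\sigma}\Omega_{\sigma'}$.
\item For almost every $\sigma>0$ the set $\Omega_\sigma$ is a smooth domain.
\item For such $\sigma$, for $0\le\sigma'<\sigma$, and for $U\in C(\overline{\Omega_\sigma})$ harmonic in $\Omega_\sigma$,
\begin{equation}\label{eq:quad}
\int_{\Omega_\sigma\setminus\Omega_{\sigma'}}U=(\sigma-\sigma')\int U\,d\zeta.
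\end{equation}
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:loc}
For every $\varepsilon>0$ there is $C_\varepsilon$, depending only on $\varepsilon$ and $\mu$, with the following property. If $\Omega$ is a smooth domain, $0\le b\in C(\partial\Omega)$ and $U=\mH_\Omega[b]$, then
\[
\big|\mH_\Omega[\mu b](z)-\mu(z)U(z)\big|\le\varepsilon U(z)+C_\varepsilon v_\Omega(z)\int_\Omega U,\qquad z\in\Omega.
\]
\end{lemma}

\begin{proof}
Choose $\delta$ so that $|\mu(z)-\mu(z')|\le\varepsilon$ whenever $|z-z'|\le3\delta$. Let $0\le\chi\le1$ be continuous, equal to $0$ on $B(z,2\delta)$ and to $1$ outside $B(z,3\delta)$. Put $U'=\mH_\Omega[\chi b]\le U$. The left-hand side is at most $\varepsilon U(z)+\|\mu\|_\infty U'(z)$.

Extended by zero, $U'$ is subharmonic in $B(z,2\delta)$. So $U'\le(\pi\delta^2)^{-1}\int_\Omega U$ on $\overline{B(z,\delta)}$. On $\Omega\cap B(z,\delta)$ we compare $U'$ with the harmonic function
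\[
z'\mapsto\frac{|z'-z|^2+4v_\Omega(z')}{\pi\delta^4}\int_\Omega U.
\]
The maximum principle gives $U'(z)\le4(\pi\delta^4)^{-1}v_\Omega(z)\int_\Omega U$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:gr}]
Let $\mA$ be the class of smooth domains containing the compact set $Z$. Then $\inf_\mA\mJ=h$. Indeed, we can add to any open set a small neighbourhood of $Z$ at an arbitrarily small cost, and then exhaust the result by smooth domains.

Sets with $\mJ(\Omega)\le h+1$ have uniformly bounded area. Since $\int v_\Omega\le C|\Omega|^2$, the quantity
\[
\tau(\delta)=\sup\Big\{\int_\Omega v_\Omega:\ \Omega\in\mA,\ \mJ(\Omega)\le h+\delta\Big\}
\]
has a finite limit as $\delta\to0$. Given a small $\eta>0$, choose $\Omega\in\mA$ with
\[
\mJ(\Omega)\le h+\eta^2,\qquad\int_\Omega v_\Omega\ge\tau(\eta^2)-\eta.
\]
Below $C$ does not depend on $\eta$, and $o(1)$ refers to $\eta\to0$.

Let $\nu$ be the measure on $\partial\Omega$ with density $|\nabla v_\Omega|$. By Green's formula $\int U\,d\nu=\int_\Omega U$ for $U\in C(\overline\Omega)$ harmonic in $\Omega$. We apply Lemma \ref{lem:hs} with $\zeta=\nu/\mu$. The total mass of $\zeta$ is at most $C$, so $\mJ(\Omega_\sigma)\le h+C\eta$ for $\sigma\le\eta$.

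The function $\sigma\mapsto\mJ(\Omega_\sigma)$ is the sum of a nonincreasing function and a Lipschitz function. Hence
\[
\int_0^\eta-\frac d{d\sigma}\mJ(\Omega_\sigma)\,d\sigma\le\mJ(\Omega)-\mJ(\Omega_\eta)\le\eta^2.
\]
We can therefore fix $\sigma\in(0,\eta)$ such that $\Omega'=\Omega_\sigma$ is a smooth domain and $-\frac d{d\sigma}\mJ(\Omega_\sigma)\le2\eta$.

Let $g_j$ be the projections associated with $\Omega'$ and put $B=\sum_{j<k}m_j|g_j-g_{j+1}|^2$, a continuous function on $\overline{\Omega'}$. For $\sigma'<\sigma$ let $\tilde g_j$ be the projections associated with $\Omega_{\sigma'}$. They vanish outside $\Omega_{\sigma'}$, so
\[
\mE_j(\Omega_{\sigma'})-\mE_j(\Omega')=\|g_j-\tilde g_j\|_2^2\ge\int_{\Omega'\setminus\Omega_{\sigma'}}|g_j|^2.
\]
Since $Z\subset\Omega_{\sigma'}$, hypothesis \eqref{eq:hyp} gives
\[
\mJ(\Omega_{\sigma'})-\mJ(\Omega')\ge\int_{\Omega'\setminus\Omega_{\sigma'}}\mu(B-\lambda).
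\]
As $\sigma'\uparrow\sigma$, the set $\Omega'\setminus\Omega_{\sigma'}$ has area $O(\sigma-\sigma')$ and shrinks to $\partial\Omega'$. So we may replace the integrand by the harmonic extension of its boundary values, with an error $o(\sigma-\sigma')$. Using \eqref{eq:quad} we conclude that
\begin{equation}\label{eq:stat}
\int\mH_{\Omega'}[\mu B]\,d\zeta\le\lambda\int\mH_{\Omega'}[\mu]\,d\zeta+2\eta.
\end{equation}

It remains to remove the factor $\mu$. The function $v_{\Omega'}-v_\Omega$ is harmonic in $\Omega$ and equals $v_{\Omega'}$ on $\partial\Omega$. Thus
\[
\int v_{\Omega'}\,d\nu=\int_\Omega(v_{\Omega'}-v_\Omega)\le\tau(C\eta)-\tau(\eta^2)+\eta=o(1).
\]
If $b\ge0$ and $U=\mH_{\Omega'}[b]$, then \eqref{eq:quad} with $\sigma'=0$ gives $\int_{\Omega'\setminus\Omega}U\le C\eta\int U\,d\nu$. Hence $\int U\,d\nu=(1+o(1))\int_{\Omega'}U$. We integrate Lemma \ref{lem:loc} for $\Omega'$ against $\zeta$, and let $\eta\to0$ and then $\varepsilon\to0$. This yields
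\[
\int\mH_{\Omega'}[\mu b]\,d\zeta=(1+o(1))\int_{\Omega'}\mH_{\Omega'}[b],
\]
uniformly in $b\ge0$. With $b=B$ and $b=1$, inequality \eqref{eq:stat} becomes $\int_{\Omega'}\mH_{\Omega'}[B]\le\lambda|\Omega'|+o(1)$. By Proposition \ref{pro:bd}, the sets $\Omega'$ obtained from a sequence $\eta\to0$ have the required properties.
\end{proof}

\section{The weights}\label{sec:we}

We now choose the data in Proposition \ref{pro:gr} as functions of $t>0$. The choice is guided by $f=|z|^{-2s}$ and $\Omega=\{|z|^2<t\}$, for which $g_j=(-1)^jG_jt^{-s}$ on $\partial\Omega$. Put
\[
\omega_j=\varphi_j(G_j+G_{j+1}),\qquad M_k=\sum_{j=0}^{k-1}\omega_j,\qquad\lambda=t^{-s}M_k,\qquad m_j=\frac{t^s\varphi_j}{G_j+G_{j+1}},
\]
\[
a_0=t^s\varphi_0,\qquad a_j=\frac{t^s(\varphi_{j-1}+\varphi_j)}{G_j}\quad(0<j<k),\qquad a_k=\frac{t^s\varphi_{k-1}}{G_k},
\]
and let $c=t^s\psi_k/G_k$ and $\Theta=G_k^2t^{-2s}$. Note that
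\[
(2j+1)m_j=t^s\varphi_j\frac{j+\beta}{G_j}=t^s\varphi_j\frac{j+s}{G_{j+1}}.
\]
Therefore \eqref{eq:phi} gives
\begin{equation}\label{eq:Da}
\begin{gathered}
Da_0=t^se^{-t}-m_0,\qquad Da_k=(2k-1)m_{k-1}-c,\\
Da_j=(2j-1)m_{j-1}-(2j+1)m_j\qquad(0<j<k).
\end{gathered}
\end{equation}
It also gives $(D+\beta)\omega_j=G_j\psi_j-G_{j+1}\psi_{j+1}$, so that
\begin{equation}\label{eq:Dl}
(D+\beta)M_k=e^{-t}-G_k\psi_k,\qquad\lambda+D\lambda=t^{-s}e^{-t}-c\Theta.
\end{equation}

For $t_0\in(0,\infty]$ define the oriented integrals
\[
X=t^s\int_t^{t_0}e^{-y}y^{-s}\,\frac{dy}y,\qquad Y=t^{-s}\int_t^{t_0}e^{-y}y^s\,\frac{dy}y.
\]
The following inequality is proved in Section \ref{sec:ha}.

\begin{pro}\label{pro:ha}
If $M_k+X\ge0$, then $\varphi_0+Y>0$, and for all $\gamma_0,\dots,\gamma_k\ge0$,
\[
\Big(1+\frac X{M_k}\Big)\sum_{j=0}^{k-1}\varphi_j\frac{(G_j\gamma_j+G_{j+1}\gamma_{j+1})^2}{G_j+G_{j+1}}
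\le Y\gamma_0^2+\sum_{j=0}^{k-1}\varphi_j\big(G_j\gamma_j^2+G_{j+1}\gamma_{j+1}^2\big).
\]
\end{pro}

For $x\ge0$ we take $t_0=x^{-p}$, with $t_0=\infty$ if $x=0$. Define $\mu(x,t)=1+X/M_k$ and
\begin{equation}\label{eq:ell}
\ell(x,t)=t^{-s}(M_k+X)-t^s(\varphi_0+Y)x^2
=\lambda-a_0x^2+\int_{t_0}^te^{-y}(x^2y^s-y^{-s})\,\frac{dy}y.
\end{equation}
By \eqref{eq:Da} and \eqref{eq:Dl},
\begin{equation}\label{eq:Dell}
D\ell=m_0x^2-\lambda-c\Theta.
\end{equation}

\begin{lemma}\label{lem:ell}
There is a decreasing homeomorphism $x_1$ of $(0,\infty)$ such that $\ell(x,t)>0$ for $x<x_1(t)$ and $\ell(x_1(t),t)=0$. If $g_0,\dots,g_k\in\CC^N$ and $|g_0|=x\le x_1(t)$, then $\mu(x,t)>0$ and
\begin{equation}\label{eq:pt}
\sum_{j=1}^ka_j|g_j|^2-\ell(x,t)\ge\mu(x,t)\Big(\sum_{j=0}^{k-1}m_j|g_j-g_{j+1}|^2-\lambda\Big).
\end{equation}
\end{lemma}

\begin{proof}
Fix $t$. As $x$ increases, $X$ decreases strictly to $-\infty$, and it vanishes at $x=t^{-s}$. So $M_k+X$ has a unique zero $x_*>t^{-s}$. For $x\le x_*$, Proposition \ref{pro:ha} with $\gamma_j=t^s|g_j|/G_j$ and the triangle inequality give \eqref{eq:pt}.

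The last integrand in \eqref{eq:ell} vanishes at $y=t_0$. Hence $\partial_x\ell=-2xt^s(\varphi_0+Y)<0$ for $0<x\le x_*$. Also $\ell(t^{-s},t)=t^{-s}(M_k-\varphi_0)>0$ and $\ell(x_*,t)<0$. So $\ell(\cdot,t)$ has exactly one zero $x_1(t)$ in $[0,x_*]$. It lies in $(t^{-s},x_*)$, and it is a $C^1$ function of $t$ by the implicit function theorem.

Taking $x=x_1$ and $g_1=\dots=g_k=0$ in \eqref{eq:pt} we get $m_0x_1^2\le\lambda$. Then \eqref{eq:Dell} shows that $D\ell<0$ at $x=x_1$, so $x_1$ is strictly decreasing. Finally $\varphi_j\le\varphi_0$ by \eqref{eq:phi}, so $t^{-2s}<x_1^2\le\lambda/m_0\le C_{k,p}\,t^{-2s}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
For $t>0$ put
\[
x_t(z)=\min(|f(z)|,x_1(t)),\qquad L_t(z)=\ell(x_t(z),t),\qquad Z_t=\{|f|\ge x_1(t)\}.
\]
Let $\mJ_t$ and $h(t)$ be the functional and the infimum from Section \ref{sec:gr}, with the weights $a_j(t)$ and the cost $L_t$. By Lemma \ref{lem:ell}, Proposition \ref{pro:gr} applies with $\mu(z)=\mu(x_t(z),t)$.

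Almost minimal sets have bounded area, locally uniformly in $t$, and $\mE_j\le\|f\|_2^2$. So $h$ is locally Lipschitz. Moreover $h\ge0$, and $h(t)\le\mJ_t(\emptyset)\to0$ as $t\to0$.

Fix a point $t$ at which $h$ is differentiable, and let $\Omega^i$ be the sets from Proposition \ref{pro:gr}. Since $x_1$ is decreasing, the right derivative of $L_t(z)$ with respect to $\log t$ is $0$ on $Z_t$. Outside $Z_t$ it is given by \eqref{eq:Dell} with $x=|f(z)|$. By dominated convergence on the support of $f$, the right difference quotients of $\mJ_t(\Omega^i)$ converge uniformly in $i$. Since $h(t')\le\mJ_{t'}(\Omega^i)$ and $\mJ_t(\Omega^i)\to h(t)$, we get
\[
Dh\le\limsup_{i\to\infty}\Big(\sum_{j=1}^kDa_j\,\mE_j(\Omega^i)+\int_{\Omega^i\setminus Z_t}(m_0|f|^2-\lambda-c\Theta)\Big).
\]
By \eqref{eq:Da} and Proposition \ref{pro:gr}, with all $\mE_j$ evaluated at $\Omega^i$,
\[
\sum_{j=1}^kDa_j\,\mE_j=\sum_{j=0}^{k-1}(2j+1)m_j(\mE_{j+1}-\mE_j)+m_0\mE_0-c\,\mE_k
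\le\lambda|\Omega^i|+m_0\mE_0-c\,\mE_k+o(1).
\]
Recall that $Z_t\subset\Omega^i$ and that $\mE_k(\Omega^i)+\Theta|\Omega^i|\ge E(\Theta)$. It follows that
\[
Dh+c\,E(\Theta)\le m_0\int_{\CC\setminus Z_t}|f|^2+(\lambda+c\Theta)|Z_t|.
\]

We integrate this against $dt/t$ and use $h(0+)=0\le h$. The left-hand side in Theorem \ref{thm3} is then at most $\int_\CC\Phi(|f|)$, where $\Phi(0)=0$ and, with $t_1=x_1^{-1}(x)$,
\[
\Phi(x)=x^2\int_0^{t_1}m_0\,\frac{dt}t+\int_{t_1}^\infty(\lambda+c\Theta)\,\frac{dt}t.
\]
We have $a_0(0+)=0$ and $\lambda(\infty)=0$. So \eqref{eq:Da} and \eqref{eq:Dl} give
\[
\Phi(x)=x^2\int_0^{t_1}t^se^{-t}\,\frac{dt}t+\int_{t_1}^\infty t^{-s}e^{-t}\,\frac{dt}t+\lambda(t_1)-a_0(t_1)x^2.
\]
By \eqref{eq:ell} and $\ell(x,t_1)=0$, the effect of the last two terms is to replace $t_1$ by $t_0=x^{-p}$ in both integrals. Thus $\Phi(x)=\int_0^\infty t^se^{-t}\min(x^2,t^{-2s})\,dt/t$, which completes the proof.
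\end{proof}

\section{A discrete Hardy inequality}\label{sec:ha}

It remains to prove Proposition \ref{pro:ha}. We first treat infinite sequences, and then pass to finite ones. Put
\[
M=\sum_{j\ge0}\omega_j,\qquad\beta_j=\frac{G_j}{G_j+G_{j+1}}=\frac{j+\beta}{2j+1},\qquad\Lambda_j=\frac1{\omega_j}\sum_{i>j}\omega_i,\qquad\Lambda=\Lambda_0.
\]
The numbers $\beta_j$ increase from $\beta$ to $\frac12$, and $\omega_0=\varphi_0/\beta$. Integrating \eqref{eq:Dl} and letting $k\to\infty$ we find
\[
M=\int_0^1e^{-ty}y^{-s}\,dy,\qquad(D+\beta)M=e^{-t}.
\]
We also use the following positive functions of $t$:
\[
n=\frac1{\varphi_0}-1,\quad
\kappa=\frac{\varphi_0}M=\frac\beta{1+\Lambda},\quad
\rho=\frac{\beta\Lambda}{s(1+\Lambda)},\quad
\nu=\frac{e^{-t}}{\varphi_0},\quad
\bar\nu=\frac\kappa{\beta(1+\rho)^2}.
\]
They satisfy
\begin{equation}\label{eq:rel}
\kappa=\beta-s\rho,\qquad1-\kappa=s(1+\rho),\qquad\kappa+\rho=\beta(1+\rho).
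\end{equation}

\subsection{Estimates for the weights}

\begin{lemma}\label{lem:est}
We have $\Lambda_j\le\Lambda$ for all $j$, and
\[
\Lambda\le\frac{sn}{1+\beta},\qquad\rho\le\frac n{3+n},\qquad\bar\nu\ge\frac3{3+4n},\qquad\nu\le\bar\nu.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:phi}, the ratio $r_j=\varphi_{j+1}/\varphi_j$ solves $Dr_j=\frac t2(1-r_j^2)-(2j+2)r_j$, with $r_j(0+)=0$. Hence $d_j=r_j-r_{j+1}$ solves
\[
Dd_j+\big(\tfrac t2(r_j+r_{j+1})+2j+2\big)d_j=2r_{j+1}>0,
\]
and so $d_j>0$. The ratio
\[
\frac{G_{j+1}+G_{j+2}}{G_j+G_{j+1}}=1+\frac{2\alpha(j+1)}{(2j+1)(j+1+\beta)}
\]
also decreases with $j$. Thus $\omega_{j+1}/\omega_j$ decreases, and $\Lambda_j\le\Lambda$.

Next, we have the expansions
\[
\beta M=e^{-t}\sum_{i\ge0}\frac{t^i}{(1+\beta)_i},\qquad
\varphi_0=e^{-t}\sum_{i\ge0}\frac{t^i}{(2)_i},\qquad
1-\varphi_0=e^{-t}\sum_{i\ge0}\frac{i\,t^i}{(2)_i}.
\]
By induction $(2)_i/(1+\beta)_i\le1+si/(1+\beta)$. Hence $\beta M\le\varphi_0+s(1-\varphi_0)/(1+\beta)$, which is the bound for $\Lambda$. Both $\rho$ and $1/\bar\nu=(1+\Lambda)(1+\rho)^2$ increase with $\Lambda$. Therefore
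\[
\rho\le\frac{\beta n}{1+\beta+sn}\le\frac n{3+n},\qquad
\frac1{\bar\nu}\le\frac{(1+\beta+n)^2}{(1+\beta)(1+\beta+sn)}\le1+\frac{4n}3.
\]
In each chain the last step follows by clearing denominators and comparing coefficients of the powers of $n$, using $\beta\le\frac12$.

Finally, $\nu\le\bar\nu$ is equivalent to $\beta e^{-t}(M-\varphi_0)^2\le s^2\varphi_0^2M$. Integration by parts gives $M-\varphi_0=s\int_0^1\varphi_0(ty)y^{-s}dy$. The function $e^{t/2}\varphi_0(t)=\frac2t\sinh\frac t2$ is increasing. By the Cauchy--Schwarz inequality,
\[
M-\varphi_0\le s\,e^{t/2}\varphi_0\int_0^1e^{-ty/2}y^{-s}dy\le s\,e^{t/2}\varphi_0\,(M/\beta)^{1/2}.\qedhere
\]
\end{proof}

\subsection{A differential inequality}
By continuity it suffices to prove Proposition \ref{pro:ha} for $t_0<\infty$. Fix such $t_0$ and put
\[
\bar\mu=1+\frac XM,\qquad w=\frac Y{\varphi_0},\qquad
\theta=\begin{cases}2\alpha/(4+n),&t<t_0,\\0,&t\ge t_0,\end{cases}\qquad u=\frac w{1+\theta w},
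\]
\[
a=\frac1{1+w},\qquad b=\frac1{1-\rho u},\qquad H=\beta a+sb.
\]
Both $w$ and $X$ have the sign of $t_0-t$. If $t<t_0$, then $Y\le e^{-t}/t$, so $w\le1/(e^t-1)$. Since $e^{-t}\le\varphi_0^2$, we obtain
\begin{equation}\label{eq:w}
1-a\le\frac1{(1+n)^2},\qquad0<u\le w\le\frac1{n(2+n)},\qquad\rho u\le\frac16\qquad(t<t_0).
\end{equation}

\begin{lemma}\label{lem:ode}
If $\bar\mu>0$, then $w>-1$ and $H\le1/\bar\mu$.
\end{lemma}

\begin{proof}
We have $DX=sX-e^{-t}$, $DY=-sY-e^{-t}$ and $D\varphi_0=e^{-t}-\varphi_0$. Hence
\[
D\bar\mu=\bar\mu-1-\nu\kappa\bar\mu,\qquad Dw=\beta w-\nu(1+w),\qquad D\rho=\kappa\big(1-\nu(1+\rho)\big).
\]
Also $D(t^{-s}(M+X))=-t^{-s}M<0$, so the set where $\bar\mu>0$ is an interval containing $(0,t_0]$. We work on the largest subinterval containing $t_0$ on which $w>-1$, and show that $\Xi=1/\bar\mu-H\ge0$ there. This gives $1+w\ge\beta\bar\mu$, so the subinterval is the whole interval.

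We have $\Xi(t_0)=0$. For $t\ne t_0$,
\begin{align*}
D(1/\bar\mu)&=\bar\mu^{-2}-(1-\nu\kappa)\bar\mu^{-1},\qquad Da=\nu a-\beta a(1-a),\\
Db&=b^2\big(u\,D\rho+\rho(1-\theta u)^2Dw-\rho u^2D\theta\big).
\end{align*}
Substituting $1/\bar\mu=H+\Xi$ and using \eqref{eq:rel} we get
\begin{equation}\label{eq:Xi}
D\Xi=(\bar\mu^{-1}+H-1+\nu\kappa)\,\Xi+sb^2\big(F_0+\nu F_1+\rho u^2D\theta\big),
\end{equation}
where
\begin{align*}
F_0&=-\beta(1-a)-\beta u-\beta a\rho^2u^2+\rho u(2s+\beta\theta u),\\
F_1&=\kappa(1+u)+\rho(1-\theta u)^2(1+w)-(\kappa+\rho)a(1-\rho u)^2.
\end{align*}
It suffices to show that the last term in \eqref{eq:Xi} is nonnegative for $t>t_0$ and nonpositive for $t<t_0$.

We will replace $\nu$ by $\bar\nu$. Besides \eqref{eq:rel}, we use the identities
\[
1-a=u\big(a+\theta(1-a)\big),\qquad(1-\theta u)^2(1+w)=1+u-\theta u\big(2+(1-\theta)u\big).
\]
They give $F_0+\bar\nu F_1=\rho uF$, where
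\[
F=(1-a)\Big[\alpha(1+\rho)-\frac\theta{1+\rho}+\theta\rho u\Big(\beta+\frac\kappa{1+\rho}\Big)\Big]
+\theta\Big[\beta u-\bar\nu\big(2+(1-\theta)u\big)\Big].
\]

Let $t>t_0$, so that $\theta=0$ and $u=w<0$. Then $F_1=(\kappa+\rho)a\big((1+w)^2-(1-\rho w)^2\big)<0$. Since $\nu\le\bar\nu$,
\[
F_0+\nu F_1\ge\rho uF=\alpha\rho(1+\rho)aw^2\ge0.
\]

Let $t<t_0$. Then $D\theta\le0$ because $n$ is increasing, and $F_1>0$ because $1-\theta u\ge a$. So it is enough to prove $F\le0$. Using $\kappa\le\beta$, $(1+\rho)^{-1}\ge1-\rho$ and $1-\theta\ge2\beta$, we find
\[
\frac F\theta\le(1-a)\Big[1+\frac n2+\rho\Big(3+\frac n2\Big)\Big]+2\beta u\Big[\frac12+\rho(1-a)-\bar\nu\Big]-2\bar\nu.
\]
We estimate the terms by Lemma \ref{lem:est} and \eqref{eq:w}. The first bracket is at most
\[
1+n+\frac{3n}{2(3+n)}\le\frac54(1+n),
\]
so the first term is at most $5/(3+4n)$. Since $\rho(1-a)\le\frac1{12}$, the second bracket is at most
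\[
\frac7{12}-\frac3{3+4n}=\frac{28n-15}{12(3+4n)}\le\frac{n(2+n)}{2(3+4n)},
\]
so the second term is at most $1/(2(3+4n))$. Altogether $F/\theta\le(5+\frac12-6)/(3+4n)<0$.
\end{proof}

\subsection{Summation}
Put $u_0=w$ and $u_j=u$ for $j\ge1$, and define
\[
p_j=\beta_j+\kappa u_j(1+\Lambda_j),\qquad q_j=1-\beta_j-\kappa u_{j+1}\Lambda_j,\qquad
H_j=\frac{\beta_j^2}{p_j}+\frac{(1-\beta_j)^2}{q_j}.
\]

\begin{lemma}\label{lem:edge}
If $w>-1$, then $p_j>0$, $q_j>0$ and $H_j\le H$ for all $j\ge0$.
\end{lemma}

\begin{proof}
We have $\kappa(1+\Lambda)=\beta$ and $\kappa\Lambda=s\rho$. Positivity follows from this, $\Lambda_j\le\Lambda$ and \eqref{eq:w}. It also follows that $H_0=H$.

Let $j\ge1$. Put $y=\beta u$ and $r=\Lambda/(1+\Lambda)$, so that $ry=s\rho u$. We can write
\[
H_j=1-\kappa u+\frac{(\kappa u(1+\Lambda_j))^2}{p_j}+\frac{(\kappa u\Lambda_j)^2}{q_j}.
\]
For either sign of $u$, both fractions increase with $\Lambda_j$. Hence $H_j\le K(\beta_j)$, where
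\[
K(x)=1-\kappa u+\frac{y^2}{x+y}+\frac{r^2y^2}{1-x-ry}.
\]
Direct computation gives
\begin{equation}\label{eq:K}
K(\beta)-H=\frac u{1+u}\cdot\frac{\theta\beta w}{1+w},\qquad
K(\beta)-K(\beta_j)=(\beta_j-\beta)(1-\chi_1\chi_2)\,\frac u{1+u}\cdot\frac y{\beta_j+y},
\end{equation}
with the positive numbers
\[
\chi_1=\frac{\rho(1+u)}{1-\rho u},\qquad\chi_2=\frac{r(\beta_j+y)}{1-\beta_j-ry}.
\]
Since $\beta_j\le\frac12$, we have $\chi_2\le1$ as soon as $4\Lambda y\le1$. This condition is trivial for $w\le0$. For $w>0$ it follows from $4\Lambda y\le4s\beta/(2+n)$.

If $w\le0$, then $\theta=0$ and $\chi_1\le\rho<1$. So \eqref{eq:K} gives $K(\beta_j)\le K(\beta)=H$.

If $w>0$, then Lemma \ref{lem:est} and \eqref{eq:w} give
\[
\chi_1\le\frac{(1+n)^2}{n^2+5n+5}\le\frac{1+n}{4+n}.
\]
Moreover $1-\beta/\beta_j\ge1-\beta/\beta_1=\alpha/(1+\beta)\ge\frac23\alpha$. Hence $(\beta_j-\beta)(1-\chi_1\chi_2)\ge\theta\beta_j$. In particular $\theta\beta_j+\beta\le\beta_j$, so
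\[
\frac y{\beta_j+y}=\frac{\beta w}{\beta_j+(\theta\beta_j+\beta)w}\ge\frac{\beta w}{\beta_j(1+w)}.
\]
Now \eqref{eq:K} shows that $K(\beta)-K(\beta_j)\ge K(\beta)-H$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:ha}]
Since $M>M_k$, the hypothesis gives $\bar\mu>0$. By Lemma \ref{lem:ode} we have $\varphi_0+Y=\varphi_0(1+w)>0$.

Let $(\gamma_j)_{j\ge0}$ be a bounded nonnegative sequence and write $\bar\gamma_j=\beta_j\gamma_j+(1-\beta_j)\gamma_{j+1}$. Lemmas \ref{lem:ode} and \ref{lem:edge} and the Cauchy--Schwarz inequality give $\bar\mu\bar\gamma_j^2\le p_j\gamma_j^2+q_j\gamma_{j+1}^2$. We multiply by $\omega_j$ and sum over $j$. The terms containing $u_j$ telescope, because $\omega_j\Lambda_j=\omega_{j+1}(1+\Lambda_{j+1})$, and they leave $\kappa wM\gamma_0^2=Y\gamma_0^2$. Subtracting $\sum\omega_j\bar\gamma_j^2$ from both sides we obtain
\begin{equation}\label{eq:inf}
\frac XM\sum_{j\ge0}\omega_j\bar\gamma_j^2\le Y\gamma_0^2+\sum_{j\ge0}\omega_j\beta_j(1-\beta_j)(\gamma_{j+1}-\gamma_j)^2.
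\end{equation}
The inequality in the proposition is \eqref{eq:inf} with $M_k$ in place of $M$ and both sums restricted to $j<k$.

Given $\gamma_0,\dots,\gamma_k$, suppose first that $X\ge0$ and put $\gamma_j^*=\max_{i\le\min(j,k)}\gamma_i$. Then $\gamma_0^*=\gamma_0$. The increments of $\gamma^*$ are at most those of $\gamma$ in absolute value for $j<k$, and they vanish for $j\ge k$. The sequence $\bar\gamma_j^*$ is nondecreasing and dominates $\bar\gamma_j$ for $j<k$. Therefore
\[
\frac1M\sum_{j\ge0}\omega_j(\bar\gamma_j^*)^2\ge\frac1{M_k}\sum_{j<k}\omega_j\bar\gamma_j^2,
\]
and \eqref{eq:inf} applied to $\gamma^*$ gives the claim. If $X<0$ we use the running minimum instead, which reverses the last inequality.
\end{proof}

\section{Appendix}

We use two known results.

\emph{Partial balayage} \cite{GS}. Let $\varpi$ be a finite positive measure on $\CC$ with compact support. There is a smallest lower semicontinuous function $W\ge0$ with $\Delta W\le1-\varpi$. It has compact support. The measure $\varpi+\Delta W$ has a density between $0$ and $1$, and this density equals $1$ on $\{W>0\}$.

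\emph{Generic regularity} \cite[Theorem 1.1]{FRS}; the planar case goes back to \cite{Mo}. Let $B$ be a disc and $I$ a compact interval. Let $W_\sigma(z)\ge0$ be continuous on $\overline B\times I$ and nondecreasing in $\sigma$, with $\Delta W_\sigma=\ind{\{W_\sigma>0\}}$ in $B$. Suppose that for every $\sigma$ and every compact $K\subset\partial B\cap\{W_\sigma>0\}$ there is $c>0$ such that $W_{\sigma'}-W_\sigma\ge c(\sigma'-\sigma)$ on $K$ for all $\sigma'>\sigma$. Then for almost every $\sigma$ all points of $B\cap\partial\{W_\sigma>0\}$ are regular. Near a regular point the free boundary is an analytic arc with $\{W_\sigma>0\}$ on one side of it \cite{Ca,KN}.

\begin{proof}[Proof of Lemma \ref{lem:hs}]
Let $W_\sigma$ be the function associated with $\varpi=\ind\Omega+\sigma\zeta$. Then $W_0=0$, and $W_\sigma$ is nondecreasing in $\sigma$ by minimality. It is continuous in $z$, because $\Delta W_\sigma+\sigma\zeta$ is bounded. For $\sigma>0$ put $\Omega_\sigma=\{W_\sigma>0\}$.

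Let $z\in\partial\Omega$. Since $\Delta W_\sigma\le1-\sigma\zeta$, the mean of $W_\sigma$ over $\partial B(z,r)$ is at most $W_\sigma(z)+r^2/4-c\sigma r$ for small $r$, with $c>0$. Hence $W_\sigma(z)>0$. As $W_\sigma$ is superharmonic in $\Omega$, it follows that $\overline\Omega\subset\Omega_\sigma$.

Outside $\overline\Omega$ the function $W_\sigma$ belongs to $W^{2,2}_{\rm loc}$, so its Laplacian vanishes almost everywhere on $\{W_\sigma=0\}$. Thus
\[
\Delta W_\sigma=\ind{\Omega_\sigma\setminus\Omega}-\sigma\zeta.
\]
Integrating this identity gives the area of $\Omega_\sigma\setminus\Omega$. Writing $W_\sigma$ as the logarithmic potential of its Laplacian, we see that it is jointly continuous in $(z,\sigma)$. This proves (1).

By the maximum principle every component of $\Omega_\sigma$ contains a component of $\overline\Omega$. So the Green potential of $\zeta$ in $\Omega_\sigma$ is positive, and it is bounded below on compact subsets. For $\sigma'>\sigma$ the function $W_{\sigma'}-W_\sigma$ is nonnegative and has Laplacian $-(\sigma'-\sigma)\zeta$ in $\Omega_\sigma$. It is therefore at least $\sigma'-\sigma$ times this potential. So the generic regularity theorem applies in every disc whose closure does not meet $\overline\Omega$. Countably many such discs cover $\CC\setminus\overline\Omega$, and (2) follows.

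For (3), assume first that $U$ is smooth on $\overline{\Omega_\sigma}$ and extend it smoothly to $\CC$. The function $W_\sigma-W_{\sigma'}$ vanishes outside $\Omega_\sigma$. Hence
\[
\int U\,\Delta(W_\sigma-W_{\sigma'})=\int(W_\sigma-W_{\sigma'})\,\Delta U=0,
\]
which is \eqref{eq:quad}. The general case follows by uniform approximation of the boundary values.
\end{proof}

\end{document}
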